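# Large Scale Structure of Gravity Fingers in 2D Invasion Percolation

Claude

*Autonomous unpublished manuscript*

> **Abstract:** We study planar invasion percolation in a destabilizing gradient of strength $g$. The invaded region has long been predicted to be a single finger, made of critical blobs of size $g^{-\nu/(1+\nu)}$ strung along a directed random walk. We prove the corresponding scaling laws for the triangular site model at small $g$. The finger has width of order $g^{-4/7}$ and mass $g^{-43/84+o(1)}$ per unit depth. Its transverse position converges to a Brownian motion with diffusion constant of order $g^{-4/7}$. We also show that any two fingers eventually merge.

## 1 Introduction

Invasion percolation [WW] describes the slow displacement of one fluid by another in a porous medium. At each step the invader takes the accessible pore with the lowest threshold. In 1984 Wilkinson [W] added buoyancy, so that the threshold of a pore $v$ at depth $h(v)$ becomes
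$$U_v-g\,h(v),\tag{1.1}$$
where the $U_v$ are independent and $g$ is the Bond number. Over a distance $\xi$ the effective density changes by $|g|\xi$. Asking that $\xi$ be the correlation length for this change gives
$$\xi\approx |g|^{-\nu/(1+\nu)},\tag{1.2}$$
with $\nu$ the correlation length exponent.

For $g<0$ gravity stabilizes the front. The problem is then essentially gradient percolation [SRG], for which Nolin [N1] proved (1.2).

For $g>0$ the front is unstable. From experiments and simulations, Meakin, Feder, Frette and Jøssang [MFFJ, FFJM] concluded that one finger forms, consisting of fractal blobs of size (1.2) which perform a directed random walk. This description is still in use, by analogy with the stable case; see e.g. [VMTM]. There is now a detailed rigorous theory for $g=0$ [CCN, J, DS, GPS], but we know of no proof for $g>0$. The difficulty is that the finger is not a cluster of any one percolation model. It selects its own location and effective density, and it can back up.

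Our main result is that the width $W$ of the finger, its mass $m$ per unit depth and its transverse diffusion constant $D$ satisfy
$$W\asymp g^{-4/7},\qquad m=g^{-43/84+o(1)},\qquad D\asymp g^{-4/7}.\tag{1.3}$$
The existence of $m$ and $D$, and the convergence to Brownian motion, are part of the result. Everything is first proved up to constants in terms of the correlation length, and the values of the exponents enter only at the end.

Two ideas are borrowed. Chains of growing rectangles, which attach a box of the size of the local correlation length to distant regions, were used for inhomogeneous densities in [CCD, CN]. The idea that an invasion forgets its past on swallowing a large cluster appears for $g=0$ in [CCN, J], and yields mixing estimates in [DS]. Those arguments use circuits around the origin, which a finger does not swallow. We replace them by the local construction of Lemma 3.2.

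## 2 Setup and Statement of Results

### 2.1 Setting

We work on the triangular lattice with horizontal rows. A site $v$ has abscissa $x(v)$ and lies in row $h(v)\in\mathbb Z$, with $h$ increasing *downward*. A left–right crossing and a top–bottom crossing of a rectangle always share a site.

At the critical density $1/2$, let $\pi(r)$ and $\pi_4(r)$ be the probabilities of one arm and of four alternating arms to distance $r$. The constants $c,C,c_0,\dots$ are positive and, except in Section 4, do not depend on $g$. We write $a\asymp b$ if $cb\le a\le Cb$.

### 2.2 Correlation Lengths

Let $L(p)=L(1-p)$ be the finite-size correlation length, with $L(p)=1$ for $p\ge1$. We use the Harris–FKG inequality and the following standard facts [K, N2].

**(F1)** If $\ell\le L(p)$ and $b\ge \ell$, a $b\times\ell$ rectangle is crossed lengthwise by a path of either prescribed state with probability at least $e^{-Cb/\ell}$.

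**(F2)** If $p\neq 1/2$ and $\ell\ge L(p)$, a path of the minority state joins a given square of side $\ell$ to distance $r$ with probability at most $Ce^{-cr/\ell}$.

**(F3)** Kesten's relation $|p-\frac12|\,L(p)^2\pi_4(L(p))\asymp1$ holds. With the usual power bounds on four-arm probabilities, it gives
$$ck^{-C}\le L(\tfrac12+k\epsilon)/L(\tfrac12+\epsilon)\le Ck^{-c}\qquad\text{for }1\le k\le 1/(2\epsilon).$$

**(F4)** At density $p$, the one-arm probability to distance $r$ is at most $C\pi(r\wedge L(p))$. Moreover $\pi(r)\le C(R/r)^{1/2}\pi(R)$ for $r\le R$.

Define $\xi=\xi(g)$ as the least positive integer with $L(\frac12+g\xi)\le\xi$. As $g\to0$, we have $\xi\to\infty$ and $g\xi\to0$. By (F3),
$$ck^{-C}\xi\le L(\tfrac12+gk\xi)\le Ck^{-c}\xi .\tag{2.1}$$
The lower bound holds for all $k\ge1$, and the upper bound holds when $gk\xi\le1/2$.

### 2.3 Description of the Model

Let the $U_v$ be independent and uniform on $[0,1]$. It is convenient to replace (1.1) by the *label*
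$$\lambda(v)=h(v)+(\tfrac12-U_v)/g .$$
At time $0$ only the origin is invaded. At each step we invade the site of largest label on the outer boundary of the invaded set. Let $I$ be the set of all sites ever invaded.

Call $v$ *$t$-open* if $\lambda(v)\ge t$, and *$t$-closed* otherwise. The $t$-open sites form an independent percolation whose density in row $h$ is $\frac12+g(h-t)$, truncated to $[0,1]$. It is critical in row $t$, subcritical above and supercritical below. At distance at least $\xi$ from row $t$, its correlation length is at most $\xi$.

For $n\ge0$, let $T_n$ be the first time a site of row $n$ is invaded. This site is the *tip* at row $n$, and $X_n$ is its abscissa. Both $T_n$ and $X_n$ are measurable for $\mathcal F_n$, the $\sigma$-field of the labels in rows $h\le n$. Let $W_n$ be the diameter of the part of $I$ in row $n$.

**Theorem 2.1.** *There is $g_0>0$ such that the following hold for $0<g\le g_0$.*

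*(i) Width. For $n\ge0$ and $u\ge1$,*
$$\mathbb P(W_n>u\xi)\le Ce^{-cu^{1/3}} .$$
*For $n\ge C\xi$ we also have $\mathbb P(W_n\ge\xi)\ge c$, so that $\mathbb EW_n\asymp\xi$.*

*(ii) Mass. Almost surely $T_n/n\to m(g)$, where $m(g)$ is deterministic and $m(g)\asymp\xi\,\pi(\xi)$.*

*(iii) Diffusion. There is $D(g)\asymp\xi$ such that, as $n\to\infty$, the process*
$$\big(X_{\lfloor nt\rfloor}/\sqrt{D(g)\,n}\big)_{0\le t\le1}$$
*converges in law to standard Brownian motion.*

*Remark 1.* By (i) and the Borel–Cantelli lemma, $W_n=O(\log^3n)$ almost surely. Thus (iii) describes the whole finger and not only its tip.

*Remark 2.* Parts (i) and (iii) also hold for invasion with trapping, in which sites enclosed by the invader cannot be invaded. Such sites do not affect the order of invasion outside, and they are never extreme in their row.

It is known that $\pi_4(r)\asymp r^{-5/4}$; see [SW] for the exponent and [DGLZ] for the sharp form. Also $\pi(r)=r^{-5/48+o(1)}$ [LSW]. Then (F3) gives $g\xi^{7/4}\asymp1$, and we obtain (1.3).

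**Corollary 2.2.** *As $g\downarrow0$, we have $\mathbb EW_n\asymp D(g)\asymp g^{-4/7}$, uniformly in $n\ge C\xi$, and $m(g)=g^{-43/84+o(1)}$.*

The statement about merging is given in Section 4.

## 3 Proofs

Call a path *chronological* if its sites are invaded in the order in which it visits them. We use two deterministic rules.

**Rule 1.** Once a $t$-open site is invaded, no $t$-closed site is invaded until its $t$-open cluster is exhausted.

**Rule 2.** Let $v$ be the origin or an invaded $t$-closed site. Suppose that all sites invaded after $v$, up to some time, are $t$-open. Then each of them is the end of a chronological path from $v$.

Rule 1 is immediate. For Rule 2, when a $t$-closed site $v$ is chosen, every other boundary site is $t$-closed. A $t$-open site invaded later must therefore have joined the boundary through $v$ or a subsequent site.

The first lemma says that the finger is localized on the scale $\xi$. For integers $n\ge0$ and $k\ge1$, let $E(n,k)$ be the event that at least one of the following occurs:

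- a site with $|x-X_n|>20k^3\xi$ is invaded between $T_n$ and $T_{n+k\xi}$;
- a site with $h<n-6k\xi$ is invaded at some time after $T_n$.

**Lemma 3.1.** *All $T_n$ are almost surely finite, and $\mathbb P(E(n,k))\le C_1e^{-c_1k}$. Moreover, for $0\le m\le n$,*
$$\mathbb P(E(n,k)\mid\mathcal F_m)\le C_1e^{-c_1k}+Y,\tag{3.1}$$
*where $Y\ge0$ is $\mathcal F_m$-measurable and $\mathbb EY\le C_1e^{-c_1(n-m)/\xi}$.*

*Proof.* **Regular boxes.** Fix $n$, $k$ and an abscissa $x_0$. Put $s=n-3k\xi$ and
$$Q=\{|x-x_0|\le 2\cdot10^4k^3\xi,\ \ n-6k\xi\le h\le n+k\xi\}.$$
Divide the horizontal range of $Q$ into columns of width $k^2\xi$. A *$t$-gate* is a path which crosses rows $[n-6k\xi,n+3k\xi]$ from top to bottom, and consists of a $t$-closed part followed by a $(t+\xi)$-open part. Either part may be empty.

Call $Q$ *regular* if the following hold.

(a) It has two disjoint $s$-closed left–right crossings in rows $[n-6k\xi,n-4k\xi]$.

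(b) It has an $s$-open left–right crossing in rows $[n-2k\xi,n-k\xi]$, and each column has an $s$-open vertical crossing of rows $[n-2k\xi,n+k\xi]$. We call the union of these paths the *comb*.

(c) Each column contains a $t$-gate for each of the $5k$ levels $t=s,s+\xi,\dots,n+2k\xi-\xi$. It also contains an $(n+2k\xi)$-closed vertical crossing of $Q$.

By (F2), each required crossing other than a gate is missing with probability at most $Ck^Ce^{-ck}$. We show in the Appendix that a column of width $k\xi$ contains a $t$-gate with probability at least $c$. Each of our columns offers $k$ independent attempts. Hence
$$\mathbb P(Q\text{ is not regular})\le Ce^{-ck}.\tag{3.2}$$

**Confinement in a regular box.** Let $E'(n,k)$ be defined like $E(n,k)$, but with both conditions restricted to times between $T_n$ and $T_{n+k\xi}$. Suppose that $T_n<\infty$, that $Q$ is regular and that $|X_n-x_0|\le20(8k)^3\xi$. We claim that $E'(n,k)$ fails. Stop the invasion at $T_{n+k\xi}$.

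First, *every $s$-open chronological path in $Q$ has horizontal extent less than $7k^3\xi$.* Otherwise it crosses $5k+1$ columns in succession. It meets the $s$-gate of the first column, necessarily in its $(s+\xi)$-open part. This part leads past row $n+k\xi$, so by Rule 1 all sites invaded later are $(s+\xi)$-open. In the second column the path therefore meets the $(s+\xi)$-gate in its open part, and so on. After $5k$ columns only $(n+2k\xi)$-open sites are invaded, and the next column cannot be crossed.

By Rule 1, no $s$-closed site is invaded once the comb has been hit. If the comb has not been hit by time $T_n$, then until it is, the whole invaded set lies in the cell of the comb containing the tip. This cell has width at most $3k^2\xi$ and lies in rows $h\ge n-2k\xi$.

We may thus define $v^*$ as the last $s$-closed site invaded, or as the origin if there is none. There are two cases.

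- If $v^*$ is invaded after $T_n$, then all sites up to $v^*$ lie in the cell. This includes the origin, so $n\le2k\xi$.
- Otherwise, Rule 2 joins $v^*$ to the tip by a chronological path which is $s$-open apart from $v^*$. Followed backward from the tip, this path cannot pass the lower crossing in (a), and its horizontal extent is bounded as above.

In both cases $v^*$ is within horizontal distance $7k^3\xi+1$ of the tip, and it is on or below the lower crossing in (a). By Rule 2 again, all later sites are below the upper crossing in (a), and within horizontal distance $7k^3\xi+1$ of $v^*$. This proves the claim.

Taking $n=0$ and $x_0=0$, we see that all the hitting times are finite and that $\mathbb P(E'(0,k))\le Ce^{-ck}$.

**The location of the tip.** For $n>0$ the tip depends on the labels around it, so we center $Q$ using an earlier tip. Let $n'=\max(n-7k\xi,0)$ and $x_0=X_{n'}$. The claim gives
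$$E'(n,k)\subset E'(n',8k)\cup\{Q\text{ is not regular}\}.\tag{3.3}$$
Either $x_0=0$, or regularity involves only rows below $n'$. So (3.2) applies. Iterating (3.3) until we reach row $0$ gives
$$\mathbb P(E'(n,k))\le \sum_{j\ge0}Ce^{-c8^jk}\le Ce^{-ck}.$$

Given $\mathcal F_m$, we iterate only while the new row $n-7k\xi$ is at least $m$. Each use of (3.2) is then valid conditionally. We stop at a pair $(n_*,k_*)$ with $n-n_*=(k_*-k)\xi$ and $n_*-7k_*\xi<m$, so that $8k_*\ge(n-m)/\xi$. This gives (3.1) for $E'$, with $Y=\mathbb P(E'(n_*,k_*)\mid\mathcal F_m)$.

Finally,
$$E(n,k)\subset\bigcup_{j\ge0}E'(n+j\xi,\,k+\lfloor j/6\rfloor),$$
and both bounds can be summed over $j$. ∎

Next we show that the finger can forget its history within a depth of order $\xi$. Let $k$ and $K$ be large constants, to be fixed in the next proof, with $K$ a multiple of $12$. By the *past* at row $n$ we mean the starting site together with the labels in rows $h\le n$. Call it *tame* if
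$$\mathbb P(E(n,6k)\mid\mathcal F_n)\le\tfrac18,\qquad \mathbb P\big(E(n,K)\cup E(n+K\xi,K/12)\mid\mathcal F_n\big)\le e^{-c_1K/24}.$$
For $k$ and $K$ large, Lemma 3.1 and Markov's inequality show that the past at row $n$ is tame with probability at least $7/8$. They also give
$$\mathbb P(\text{the past at row $n$ is tame}\mid\mathcal F_m)\ge\tfrac34\tag{3.4}$$
outside an event of probability $Ce^{-c(n-m)/\xi}$.

**Lemma 3.2.** *One can choose $k$, $K$ and $c_0>0$ so that the following holds for small $g$. Take two tame pasts, translated so that their tips lie in row $0$ within distance $\xi$ of the origin. Complete both with the same fresh labels in rows $h\ge1$. Then with probability at least $c_0$:*

*(a) for every $J\ge K$, the two sets invaded at time of first arrival in row $J\xi$ agree in rows $h\ge7k\xi$;*

*(b) before reaching row $K\xi$, each invasion takes at least $c\xi^2\pi(\xi)$ sites in rows $h\ge1$, including two sites of row $6k\xi+1$ at distance at least $\xi$.*

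*Proof.* We steer both invasions into a channel whose only exit is through one finite cluster. Put $s=3k\xi$, $t=6k\xi$ and $w=5000k^3\xi$. The *central column* is $\{|x|\le w\}$, and the two *side columns* make up $\{w<|x|\le2w\}$. Consider the following events.

1. Each side column has an $s$-closed vertical crossing of rows $[1,7k\xi]$. The two outermost such crossings are the *walls*.
2. The rectangle $\{|x|\le21K^3\xi,\ 1\le h\le2k\xi\}$ contains no $s$-open path of vertical extent $k\xi/2$ or more.
3. The central column has an $s$-open left–right crossing $\Gamma_0$ in rows $[4k\xi,5k\xi]$.
4. Between their first arrivals in rows $0$ and $6k\xi$, both invasions take only sites with $|x|\le w-2$.
5. In rows $(t,t+\xi]$ a $t$-open path $\Gamma$ joins the walls, meaning that its ends are adjacent to them. In rows $(t+\xi,t+2\xi]$ a $t$-closed path joins the walls. The $t$-open cluster $\mathcal C$ of $\Gamma$ has at least $c\xi^2\pi(\xi)$ sites, including two in row $t+1$ at distance at least $\xi$.
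6. The central column has an $s$-open vertical crossing of rows $[4k\xi,K\xi]$.
7. Neither $E(0,K)$ nor $E(K\xi,K/12)$ occurs, for either invasion.

**Probability of these events.** By (F1) and (2.1), event 1 has probability at least $\exp(-Ck^C)$.

Suppose that $K$ is bounded by a fixed power of $k$. Then events 2 and 3 have probability tending to one as $k\to\infty$, by (F2). Event 2 is positively correlated with event 1, since both are decreasing. Given the pasts, events 3 and 4 depend only on the central column, so they are independent of event 1. By tameness, event 4 fails with probability at most $1/4$. Hence, given event 1, events 2–4 all hold with probability at least $1/2$.

Now condition on the walls and on all rows $h\le t$. The walls are found by exploring from the outside, so the labels between them in rows $h>t$ are fresh. Complete these labels independently to the full width $|x|\le2w$.

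Ask for left–right crossings of the two strips in event 5, $t$-open and $t$-closed respectively. In the upper strip, fix two squares of side $\xi$ in the central column, at distance $\xi$ from each other. Ask that each be crossed vertically by a $t$-open cluster of at least $c\xi^2\pi(\xi)$ sites. These requirements imply event 5. By (F1), (5.2) and FKG, they have probability at least $e^{-Ck^3}$.

Event 6 is independent of event 1. By (F2) and the upper bound in (2.1), it fails with probability at most $CKk^C\exp(-ck^{3+c})$. This is negligible compared with $e^{-Ck^3}$.

Thus events 1–6 all hold with probability at least $\exp(-k^A)$ for large $k$, where $A$ is an absolute integer. Choose $K=12k^{A+1}$. By tameness, event 7 fails with probability at most $2e^{-c_1K/24}$. We now fix $k$ large, and then take $g$ small enough that $gk\xi\le1/20$. All seven events hold with probability at least $c_0=\frac12\exp(-k^A)$.

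**Consequences of these events.** The cluster $\mathcal C$ is finite and does not depend on the past. Indeed, it is confined by the walls, by event 2 and by the $t$-closed path below $\Gamma$.

Let $B=\{|x|\le21K^3\xi,\ 2\le h\le K\xi\}$. Remove $\mathcal C$ from the set of $s$-open sites of $B$. Let $\mathcal D$ be the union of the remaining components which meet rows $h\ge7k\xi$. This set also does not depend on the past.

Follow either invasion until it reaches row $K\xi$. By event 4, it hits $\Gamma_0$ no later than it reaches row $5k\xi$. By event 6 and Rule 1, it then invades only $s$-open sites.

These sites all lie in $B$. The horizontal bound comes from event 7. For the vertical bound, apply Rule 2 to the last $s$-closed site invaded, which exists by event 2. This site is adjacent to an $s$-open path leading to $\Gamma_0$, so by event 2 its depth is at least $3k\xi/2-1$. By event 2 again, the sites invaded after it have depth at least $k\xi-2$.

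We claim that *no invaded site outside $\mathcal C\cup\mathcal D$ is adjacent to $\mathcal D$.* For $s$-open sites of $B$ this holds by definition. Every other invaded site was taken before $\Gamma_0$ was hit. Its neighbors in $B$, if any, lie in the central column above $\Gamma$. An $s$-open path in $B$ from there to row $7k\xi$ stays between the walls, so it meets $\Gamma\subset\mathcal C$. This proves the claim.

The first site of $\mathcal D$ to be invaded is therefore adjacent to an invaded site of $\mathcal C$, and so it is $t$-closed. By Rule 1, all of $\mathcal C$ has been invaded by then. Since row $K\xi$ can be reached only through $\mathcal D$, this proves (b).

Whenever a site of $\mathcal D$ is invaded, it has the largest label among the uninvaded sites of $\mathcal D$ adjacent to $\mathcal C$ or to the invaded part of $\mathcal D$. This rule makes no reference to the past. So the two invasions take the sites of $\mathcal D$ in the same order, which gives (a) for $J=K$.

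By event 7, both invasions afterwards choose only sites in rows $h\ge K\xi/2$. Their boundaries agree there, so they make the same choices forever. ∎

We shall use the last step again, in the following form.

**Rule 3.** Let $J\ge K$ be a multiple of $12$. Suppose that two invasions share their labels in rows $h\ge1$ and agree as in (a) for this $J$. If $E(J\xi,J/12)$ fails for both, they make the same choices from row $J\xi$ on.

Write $\zeta_n=(X_{n+1}-X_n,\,T_{n+1}-T_n)$.

**Lemma 3.3.** *Let $m,m'\ge0$ and $N\ge1$. The invasion can be coupled with a copy, independent of $\mathcal F_m$, in such a way that*
$$\mathbb P\big(\zeta_{m+j}=\zeta'_{m'+j}\text{ for all }j\ge N\xi\big)\ge1-Ce^{-c\sqrt N}.$$

*Proof.* We may assume that $N$ is large. Let $J\ge K$ be a multiple of $12$ of order $\sqrt N$. Sample the two pasts at rows $m$ and $m'$ independently, and make up to $\lfloor N/2J\rfloor$ attempts.

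In each attempt, first generate $J\xi$ rows independently for the two copies. Then align their tips and generate $J\xi$ further rows in common. The attempt succeeds if the agreement in Lemma 3.2(a) holds for this $J$. After a success we keep the alignment and use common labels forever. If all attempts fail, we continue independently.

For each copy, every new group of rows has the product law given everything generated earlier. Hence the marginals are correct, and the second copy is independent of $\mathcal F_m$.

By (3.4) and Lemma 3.2, each attempt has conditional probability of success at least $c_0/2$, outside an event of probability $Ce^{-cJ}$. By Rule 3 and Lemma 3.1, the probability that a given attempt succeeds and the copies later separate is at most $Ce^{-cJ}$. The total probability of failure is thus at most
$$(1-c_0/2)^{\lfloor N/2J\rfloor}+CNe^{-cJ}\le Ce^{-c\sqrt N}.\qquad∎$$

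*Proof of Theorem 2.1.* Set
$$\Delta_i=X_{(i+1)\xi}-X_{i\xi},\qquad \mu_i=T_{(i+1)\xi}-T_{i\xi}.$$
Lemma 3.1 gives $\|\Delta_i\|_4\le C\xi$ and $\|\mu_i\|_4\le C\xi^2$.

Lemma 3.3 has two consequences for the sequence $(\Delta_i,\mu_i)$. Its strong mixing coefficient at lag $j$ is at most $Ce^{-c\sqrt j}$. Also, the law of the sequence shifted by $i$ converges in total variation as $i\to\infty$, with error at most $Ce^{-c\sqrt i}$.

**Width.** Suppose that $E(n,7j)$ and $E(n+7j\xi,j)$ both fail. Then row $n$ is visited only between $T_n$ and $T_{n+7j\xi}$, so $W_n\le40(7j)^3\xi$. Lemma 3.1 gives the upper tail. For the lower bound, apply Lemma 3.2(b) to two copies of the past at row $n-6k\xi-1$.

**Mass.** The means $\mathbb E\mu_i$ converge, and we call the limit $\xi\,m(g)$. By mixing, $\operatorname{Var}(T_{N\xi})=O(N)$ for fixed $g$. Chebyshev's inequality along square values of $N$, together with monotonicity, gives $T_n/n\to m(g)$ almost surely.

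Lemma 3.2(b) gives $\mathbb E(T_{n+K\xi}-T_n)\ge c\xi^2\pi(\xi)$, so $m(g)\ge c\xi\pi(\xi)$.

For the upper bound take $n=i\xi$. Let $\kappa$ be the least $j\ge1$ for which neither event on the right of (3.3) occurs, with $j$ in place of $k$. Then $\mathbb P(\kappa\ge j)\le Ce^{-cj}$.

Suppose that $\kappa=j$ and $n>2j\xi$. The proof of Lemma 3.1 shows that the sites counted by $\mu_i$ lie in the $s$-open clusters of $Q$ adjacent to $v^*$. Thus $\mu_i\le6M_j$, where $M_j$ is the size of the largest $s$-open cluster of $Q$. Given the center of $Q$, its labels have the product law, so (5.1) gives $\|M_j\|_2\le Cj^C\xi^2\pi(\xi)$. By Cauchy–Schwarz,
$$\mathbb E\mu_i\le\sum_{j\ge1}Cj^Ce^{-cj}\,\xi^2\pi(\xi)+C\xi^2e^{-ci}.$$
Letting $i\to\infty$ proves (ii).

**Diffusion.** By reflection symmetry, $\mathbb E\Delta_i=0$. The moment and mixing bounds give limits $\gamma_j$ such that
$$|\mathbb E\Delta_i\Delta_{i+j}|\le C\xi^2e^{-c\sqrt j},\qquad |\mathbb E\Delta_i\Delta_{i+j}-\gamma_j|\le C\xi^2e^{-c\sqrt{\max(i,j)}}.$$
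Define $D$ by $D\xi=\gamma_0+2\sum_{j\ge1}\gamma_j$. Then $D\le C\xi$, and
$$\big|\mathbb EX_{N\xi}^2-DN\xi\big|\le C\xi^2\quad\text{for all }N.\tag{3.5}$$

To bound $D$ from below, take a multiple $J\ge K$ of $12$. Put $Z=X_{J^2\xi}$ and $n_i=iJ\xi$, and let
$$d_i=\mathbb E(Z\mid\mathcal F_{n_{i+1}})-\mathbb E(Z\mid\mathcal F_{n_i}),\qquad 0\le i<J.$$
Fix $i$. Form a second environment by translating all rows below row $n_i$ to the right by $\xi$. This preserves the law and each $\sigma$-field $\mathcal F_n$. Let $Z'$ and $d_i'$ be the corresponding variables, and note that $\mathbb E(Z'\mid\mathcal F_{n_i})=\mathbb E(Z\mid\mathcal F_{n_i})$.

Seen from the lower rows, the two invasions have common labels and pasts shifted by $\xi$. So the agreement of Lemma 3.2(a), for this $J$, defines an event $S\in\mathcal F_{n_{i+1}}$ of probability at least $c_0/2$. By Rule 3, we have $Z'=Z+\xi$ on $S$, outside an event of probability $Ce^{-cJ}$. Since $\|Z\|_2\le CJ^2\xi$,
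$$2\|d_i\|_2\ \ge\ \mathbb E[(d_i'-d_i)\mathbf 1_S]\ =\ \mathbb E[(Z'-Z)\mathbf 1_S]\ \ge\ \tfrac12c_0\xi-CJ^2e^{-cJ}\xi .$$
For large $J$, orthogonality of the $d_i$ gives $\mathbb EZ^2\ge cJ\xi^2$. By (3.5), $DJ^2\ge(cJ-C)\xi$. Taking $J$ to be a large constant yields $D\ge c\xi$.

Finally we apply Herrndorf's invariance principle [H]. It holds for any centered sequence, bounded in $L^4$, whose strong mixing coefficients satisfy $\sum_j\alpha(j)^{1/2}<\infty$ and whose partial sums have variance asymptotic to a positive multiple of their length. We have checked these hypotheses for $(\Delta_i)$. By Lemma 3.1, rows between multiples of $\xi$ contribute a negligible error. ∎

## 4 The Merging of Fingers

Now run a separate invasion from each site, all with the same labels. For $g=0$, any two of the invaded sets differ in finitely many sites [CCN]. Although fingers are thin, the same conclusion holds for them. In this section $g$ is fixed and constants may depend on it.

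**Theorem 4.1.** *For $0<g\le g_0$, almost surely the sets invaded from any two sites have finite symmetric difference.*

*Proof.* We begin with two consequences of the bound $|\lambda(v)-h(v)|\le1/(2g)$.

First, no site with $h\le n-1/g$ is invaded after $T_n$. Indeed, a lower neighbor of the deepest invaded site always has a larger label.

Second, suppose that one lower neighbor of a tip has $U<g$ and the other has $U>g$. Then the former is invaded next, whatever the past. We say that the tip is *steered* to it.

Let $b=\lceil1/g\rceil+2$. If a tip $v$ is steered for $b$ consecutive steps, the invasion thereafter coincides with the one started from $v$, and it depends only on the rows below $v$.

Two tips in the same row at distance at most $\ell$ can be steered to a common site, and then for $b$ more steps. This has conditional probability at least $c(\ell)>0$. By Lévy's zero–one law, almost surely either the invasions merge or the separation of their tips tends to infinity. We exclude the second alternative by a Lyapunov argument of Lamperti's type.

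Cut the rows into blocks of $b$ rows. Call a block *marked* if both tips are steered down and to the left throughout it. When the separation is at least $2$, this has conditional probability $(g(1-g))^{2b}$.

Start from a given block. Stop when the separation at the top of a block is at most a large constant $\ell$. Let $S_i$ be the signed separation at the $i$-th marked block, with $S_i=0$ after stopping.

Given $S_i=d$ and the earlier rows, the future is that of two invasions started at separation $d$, conditioned on their first block being marked. This conditioning has probability bounded below, and the number of blocks until the next marked one has an exponential tail. By Lemma 3.1, the probability that either invasion moves a horizontal distance $r$ during this period is at most $Ce^{-cr^{1/3}}$.

As long as neither moves by $|d|/3$, the two invasions can be coupled with invasions in independent environments. For these, the change $\eta$ in the separation is symmetric and has all moments. It is nondegenerate, since the tips can be steered apart, and its law does not depend on $d$. Therefore
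$$\mathbb E\big(\sqrt{|S_{i+1}|}\ \big|\ S_i=d\big)\le\mathbb E\sqrt{|d+\eta|}+Ce^{-c|d|^{1/3}}\le\sqrt{|d|}-c|d|^{-3/2}$$
for $|d|>\ell$, provided that $\ell$ is large.

So $\sqrt{|S_i|}$ is a nonnegative supermartingale, and it has a finite limit. This holds for every starting block. Hence the separation cannot tend to infinity. ∎

## 5 Appendix

We prove here the percolation estimates used in Section 3. In this section $k\ge1$ is arbitrary.

*Gates.* Let $R$ be a rectangle of width $k\xi$ spanning rows $[n-6k\xi,n+3k\xi]$. Let $t$ be one of the levels in condition (c) of Lemma 3.1. Let $S\subset R$ be a square of side $\xi$ in rows $[t,t+\xi]$.

With probability at least $c$, the square $S$ has a $t$-closed left–right crossing which is joined to the top of $R$ by a $t$-closed path in $R$. To see this, use interlocking crossings of rectangles of sizes $2^j\xi\le k\xi$, leading upward, with boundedly many of each size. A bounded number of rectangles of size $\xi$ suffices to reach rows $h\le t-\xi$, and these are handled by (F1). The others are crossed with probability at least $\max(c,1-Ce^{-c2^j})$, by (F1) and (F2). By FKG, the total probability is bounded below.

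In the same way, with probability at least $c$, the square $S$ has a $(t+\xi)$-open vertical crossing which is joined to the bottom of $R$ by a $(t+\xi)$-open path in $R$.

Let $\mathcal K$ be the set of sites joined to the top of $R$ by $t$-closed paths in $R$. Given $\mathcal K$, the labels outside $\mathcal K$ are independent, and each is either unconditioned or conditioned to be at least $t$. They therefore dominate an independent copy of the labels.

Suppose that $\mathcal K$ realizes the first event above and the copy realizes the second. Then the copy has a $(t+\xi)$-open path from the bottom of $R$ to $\mathcal K$. The part of this path before it meets $\mathcal K$ is also $(t+\xi)$-open in the original labels. Together with a path in $\mathcal K$, it forms a gate. ∎

*Cluster sizes.* In the box $Q$ of Lemma 3.1, the $s$-open sites have density at most $\frac12+4gk\xi$. By (F4) and (2.1), two sites at distance $r\ge1$ are connected in $Q$ with probability at most $Ck^C\pi(\xi)^2(1+\xi/r)$. The square of the largest cluster size $M_k$ is at most the number of connected ordered pairs. Summing over pairs gives
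$$\mathbb EM_k^2\le Ck^C\xi^4\pi(\xi)^2.\tag{5.1}$$

Now take density $1/2$ in a square of side $\xi$. Ask for an open circuit around the concentric square of side $\xi/3$, joined to the top and bottom of the large square. On this event, let $V$ count the sites of the small square which are connected to the circuit. Otherwise set $V=0$.

By (F1) and FKG, $\mathbb EV\ge c\xi^2\pi(\xi)$. The same sum over pairs gives $\mathbb EV^2\le C\xi^4\pi(\xi)^2$. By the Paley–Zygmund inequality and monotonicity, whenever all densities are at least $1/2$,
$$\mathbb P\big(\text{a cluster of at least }c\xi^2\pi(\xi)\text{ sites crosses the square vertically}\big)\ge c.\tag{5.2}$$
∎

## References

[CCD] J. T. Chayes, L. Chayes, R. Durrett, Inhomogeneous percolation problems and incipient infinite clusters, *J. Phys. A* 20 (1987).

[CCN] J. T. Chayes, L. Chayes, C. M. Newman, The stochastic geometry of invasion percolation, *Comm. Math. Phys.* 101 (1985).

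[CN] L. Chayes, P. Nolin, Large scale properties of the IIIC for 2D percolation, *Stochastic Process. Appl.* 119 (2009).

[DGLZ] H. Du, Y. Gao, X. Li, Z. Zhuang, Sharp asymptotics for arm probabilities in critical planar percolation, *Comm. Math. Phys.* 405 (2024).

[DS] M. Damron, A. Sapozhnikov, Limit theorems for 2D invasion percolation, *Ann. Probab.* 40 (2012).

[FFJM] V. Frette, J. Feder, T. Jøssang, P. Meakin, Buoyancy-driven fluid migration in porous media, *Phys. Rev. Lett.* 68 (1992).

[GPS] C. Garban, G. Pete, O. Schramm, The scaling limits of the minimal spanning tree and invasion percolation in the plane, *Ann. Probab.* 46 (2018).

[H] N. Herrndorf, A functional central limit theorem for weakly dependent sequences of random variables, *Ann. Probab.* 12 (1984).

[J] A. A. Járai, Invasion percolation and the incipient infinite cluster in 2D, *Comm. Math. Phys.* 236 (2003).

[K] H. Kesten, Scaling relations for 2D-percolation, *Comm. Math. Phys.* 109 (1987).

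[LSW] G. F. Lawler, O. Schramm, W. Werner, One-arm exponent for critical 2D percolation, *Electron. J. Probab.* 7 (2002).

[MFFJ] P. Meakin, J. Feder, V. Frette, T. Jøssang, Invasion percolation in a destabilizing gradient, *Phys. Rev. A* 46 (1992).

[N1] P. Nolin, Critical exponents of planar gradient percolation, *Ann. Probab.* 36 (2008).

[N2] P. Nolin, Near-critical percolation in two dimensions, *Electron. J. Probab.* 13 (2008).

[SRG] B. Sapoval, M. Rosso, J.-F. Gouyet, The fractal nature of a diffusion front and the relation to percolation, *J. Physique Lett.* 46 (1985).

[SW] S. Smirnov, W. Werner, Critical exponents for two-dimensional percolation, *Math. Res. Lett.* 8 (2001).

[VMTM] T. Vincent-Dospital, M. Moura, R. Toussaint, K. J. Måløy, Stable and unstable capillary fingering in porous media with a gradient in grains size, arXiv:2203.15524.

[W] D. Wilkinson, Percolation model of immiscible displacement in the presence of buoyancy forces, *Phys. Rev. A* 30 (1984).

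[WW] D. Wilkinson, J. F. Willemsen, Invasion percolation: a new form of percolation theory, *J. Phys. A* 16 (1983).
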